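# Lang–Trotter on average in genus two, and the probability that a Jacobian has prime order

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge2$ we prove an asymptotic formula, uniform in $t$, for the number of principally polarized abelian varieties of dimension $g$ over $\mathbb F_p$ with Frobenius trace $t$. This was conjectured by Ma and Yap, who proved it for almost all $t$. We deduce the Lang–Trotter conjecture on average over all curves of genus two. We also determine the probabilities that the group of points has prime order and that it is cyclic. This proves three conjectures of Castryck, Folsom, Hubrechts and Sutherland. All results are unconditional.

## 1. Introduction

Fix $g\ge2$ and put $d=g(g+1)/2$. The letters $p,\ell$ denote primes. For a property $\mathcal P$ of $g$-dimensional principally polarized abelian varieties (ppavs) over $\mathbb F_p$, set
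$$\Pr\nolimits_p(\mathcal P)=p^{-d}\sum_{(A,\lambda)\text{ has }\mathcal P}\frac1{\#\mathrm{Aut}(A,\lambda)} .$$
The total mass is $1+o(1)$ as $p\to\infty$.

For $\ell\ne p$, let $\mu_\ell$ be the $\mathrm{Sp}_{2g}(\mathbb Z_\ell)$-invariant probability measure on the elements $\gamma\in\mathrm{GSp}_{2g}(\mathbb Z_\ell)$ of multiplier $p$. Put
$$v_\ell(p,t)=\lim_{k\to\infty}\ell^k\mu_\ell(\operatorname{tr}\gamma\equiv t\bmod \ell^k).$$
Let $\mathrm{ST}_g$ be the density of the trace on $\mathrm{USp}(2g)$.

### Previous results

For elliptic curves, the Lang–Trotter conjecture on average is due to Fouvry–Murty [FM] and David–Pappalardi [DP]. James–Smith [JS] treated degree two primes of number fields. Koblitz's conjecture on prime orders was proved on average in [BCD].

For $g\ge2$, the best result on traces is that of Ma and Yap [MY, Theorem 1.7]. Settling a conjecture of Ballini–Lombardo–Verzobio [BLV], they proved
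$$\sum_t\Big|\Pr\nolimits_p(\operatorname{tr}=t)-p^{-1/2}\,\mathrm{ST}_g(t/\sqrt p)\prod_{\ell\neq p}v_\ell(p,t)\Big|\ll(\log p)^{-1+\varepsilon}.$$
This gives no asymptotic for a prescribed $t$, which is what the Lang–Trotter problem [CDSS] requires. They state the pointwise version as [MY, Conjecture 1.9]. Average Lang–Trotter results in genus two were known for special one-parameter families with split Jacobians [AH].

Castryck, Folsom, Hubrechts and Sutherland [CFHS] conjectured the probabilities that a genus two Jacobian over $\mathbb F_p$ has prime order or is cyclic. To my knowledge these conjectures were open.

### New results

**Theorem A.** *For every $g\geq 2$, as $p\to\infty$,*
$$\sup_{t\in\mathbb Z}\Big|\sqrt p\,\Pr\nolimits_p(\operatorname{tr}=t)-\mathrm{ST}_g(t/\sqrt p)\prod_{\ell\ne p}v_\ell(p,t)\Big|\longrightarrow0 .$$
*The product lies between two positive constants depending only on $g$. The same formula holds for curves of genus $2$. It holds for curves of genus $3$ after averaging the counts for $t$ and $-t$.*

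Let $\mathcal F(H)$ be the set of squarefree sextics $F\in\mathbb Z[T]$ with coefficients in $[-H,H]$. Let $\pi_F(x;t)$ count the primes $p\le x$ at which the curve $y^2=F(T)$ has good reduction and Frobenius trace $t$.

**Theorem B (Lang–Trotter on average).** *Fix $t\in\mathbb Z$. If $x\to\infty$ and $H/x\to\infty$, then*
$$\frac1{\#\mathcal F(H)}\sum_{F\in\mathcal F(H)}\pi_F(x;t)\sim C_t\frac{\sqrt x}{\log x},$$
*where*
$$C_t=\frac{128}{15\pi^2}\prod_\ell\lim_{k\to\infty}\frac{\ell^k\,\#\{\gamma\in\mathrm{GSp}_4(\mathbb Z/\ell^k):\operatorname{tr}\gamma=t\}}{\#\mathrm{GSp}_4(\mathbb Z/\ell^k)}>0 .$$

**Theorem C.** *For every $g\ge2$, as $p\to\infty$,*
$$\Pr\nolimits_p(\#A(\mathbb F_p)\text{ is prime})=\frac{\mathfrak S_g(p)+o(1)}{g\log p},\qquad \mathfrak S_g(p)=\prod_{\ell\ne p}\frac{\mu_\ell(\ell\nmid\det(1-\gamma))}{1-1/\ell},$$
$$\Pr\nolimits_p(A(\mathbb F_p)\text{ is cyclic})=\prod_{\ell\ne p}\mu_\ell\big(\dim\ker(1-\gamma\bmod\ell)\le1\big)+o(1).$$

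**Corollary D.** *Conjectures 2, 3 and 5 of [CFHS] are true. Thus the Jacobian of $y^2=F(T)$, for a random squarefree sextic $F\in\mathbb F_p[T]$, satisfies both formulas of Theorem C with $g=2$. For a random monic squarefree quintic, the probability of prime order is asymptotically $9/19$ times as large.*

### Method

We use the idea that drives [JS], which goes back to [FM, DP]. One writes the size of an isogeny class in terms of $L(1,\chi)$, truncates, and averages using a Chebotarev theorem that holds on average. In higher dimension the mass formula comes from lattice counting, as in [K, AAGG, MY]. Ma and Yap also use a Chebotarev theorem in families.

A fixed trace cuts out a thin set of Weil polynomials, so degenerate isogeny classes cannot be discarded by equidistribution. Our main new tool is Proposition 3, which bounds all semisimple orbital integrals with a constant independent of $\ell$. The uniform bounds in [ST] lose a power of $\ell$. We also give one elementary criterion that removes both the secondary term of the mass formula and the exceptional $L$-functions. It does not require a generic Galois group, which matters because the group is never generic when $g=2$ and $t=0$.

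We treat prime fields only, and make no claim about curves of genus at least $4$.

## 2. Notation and quoted results

Let $G=\mathrm{Sp}_{2g}$, defined by an antidiagonal form, with Lie algebra $\mathfrak g$. Let $\mathfrak b\supset\mathfrak u$ be its upper triangular and strictly upper triangular subalgebras.

Identify $h=T^g+c_1T^{g-1}+\dots+c_g$ with $(c_1,\dots,c_g)$, and put $f_h(T)=T^gh(T+p/T)$. A similitude $\gamma$ of multiplier $p$ has characteristic polynomial $f_h$ for a unique $h=c(\gamma)$. Then $\operatorname{tr}\gamma=-c_1$ and $\det(1-\gamma)=h(p+1)$. Define
$$r(h)=h(2\sqrt p)h(-2\sqrt p),\qquad \Delta(h)=r(h)\operatorname{disc}(h).$$
For $\ell\ne p$, the polynomial $f_h$ is squarefree modulo $\ell$ exactly when $\ell\nmid\Delta(h)$. As a polynomial in $c_g$, $\Delta$ has degree $g+1$ and leading coefficient $\pm g^g$. Hence, for fixed $c_1,\dots,c_{g-1}$ and any prime $\ell$,
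$$\ell\mid\Delta(h)\quad\text{for only $O(1)$ classes $c_g \bmod \ell$.}\tag{1}$$

Put $h^*=(c_ip^{-i/2})_i$ and
$$\mathcal B=\{h\in\mathbb Z^g:h^*\in[-4^g,4^g]^g\}.$$
This box contains every $h$ arising from an abelian variety, and it has $\asymp p^{d/2}$ elements. A *slice* is a subset of $\mathcal B$ on which $c_1$ is fixed. It has $\asymp p^{(d-1)/2}$ elements.

Let $\nu_\infty$ be the density of $h^*$ when $\gamma/\sqrt p$ is Haar distributed in $\mathrm{USp}(2g)$. By Weyl's formula,
$$\nu_\infty(h^*)=(2\pi)^{-g}p^{-d/2}|\Delta(h)|^{1/2}\tag{2}$$
if all roots of $h$ lie in $[-2\sqrt p,2\sqrt p]$, and $\nu_\infty(h^*)=0$ otherwise. This is a continuous function of $h^*$ that does not depend on $p$.

Fix an integer $m_0$ and class functions $\varphi_\ell\ge0$ on $\mathrm{GSp}_{2g}(\mathbb F_\ell)$, with $\varphi_\ell=1$ for $\ell\nmid m_0$. Put
$$M(h)=\sum_{(A,\lambda):\,f_A=f_h}\frac{\prod_{\ell\mid m_0}\varphi_\ell(\mathrm{Frob}\mid A[\ell])}{\#\mathrm{Aut}(A,\lambda)},$$
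where $f_A$ is the Frobenius polynomial. The main case is $\varphi=1$. Throughout, $p$ is large, and implied constants may depend on $g,\varphi,\varepsilon$.

Besides classical results, we use the following three theorems.

**(Q1)** ([AA, Theorem 3.4], [CGH, Theorem A].) Let $\psi:X\to Y$ be a dominant morphism of finite type $\mathbb Z$-schemes with smooth, geometrically irreducible generic fibres. Suppose that $\psi_{\mathbb Q}$ is flat of relative dimension $e$ and that its fibres have rational singularities. Then $\psi$ pushes smooth compactly supported measures on $X(\mathbb Q_\ell)$ to measures with continuous density. Moreover, uniformly in $\ell$, $k$ and $y\in Y(\mathbb Z/\ell^k)$,
$$\ell^{-ke}\#\psi^{-1}(y)=\ell^{-e}\#\psi^{-1}(y\bmod\ell)+O(1/\ell).$$

**(Q2)** ([LS, §1.2].) Fix $n$ and $0<\eta<1$. There is $\kappa>0$ with the following property. Among the nontrivial Galois fields $L/\mathbb Q$ of degree at most $n$ with $|\operatorname{disc}L|\le Q$, all but $O_{n,\eta}(Q^{2\eta})$ satisfy
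$$\Big|\sum_{\ell\le y}\psi(\mathrm{Frob}_\ell)\Big|\le\frac y{\log y}e^{-\kappa\sqrt{\log y}}\qquad\text{for all }y\ge(\log Q)^{2+n/(2\eta)}$$
for every faithful irreducible character $\psi$ of $\mathrm{Gal}(L/\mathbb Q)$. Ramified primes are omitted from the sum.

**(Q3)** ([MSTT, Theorem 1.1]; the case of linear phases goes back to Zhan.) Let $P$ be the product of the primes below $\exp((\log X)^{1/10})$. Put $\Lambda^\sharp(n)=1_{(n,P)=1}\prod_{\ell\mid P}(1-1/\ell)^{-1}$. For $X^{5/8+\varepsilon}\le H\le X^{1-\varepsilon}$ and any fixed $a$,
$$\sup_\alpha\Big|\sum_{X<n\le X+H}(\Lambda-\Lambda^\sharp)(n)e^{2\pi i\alpha n}\Big|\ll_a H(\log X)^{-a}.$$

## 3. Local densities

For $\ell\neq p$ put $\xi_\ell(h)=\ell^g\mu_\ell(c(\gamma)\equiv h\bmod\ell)-1$.

**Lemma 1.** *Let $\ell\ne p$.*

(a) *The measure $c_*(\varphi_\ell\mu_\ell)$ has a density $\nu_\ell(h)$ on $\mathbb Z_\ell^g$. It is jointly continuous in $(h,p)\in\mathbb Z_\ell^g\times\mathbb Z_\ell^\times$.*

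(b) *We have $\xi_\ell\ll1/\ell$. If $\ell\nmid m_0$, then $\nu_\ell=1+\xi_\ell+O(1_{\ell\mid\Delta}/\ell)$. If $\ell\nmid m_0\Delta(h)$, then $\nu_\ell(h)=\ell^g/\#T_h(\mathbb F_\ell)$, where $T_h$ is the norm-one torus of $\mathbb F_\ell[T]/(f_h)$ over $\mathbb F_\ell[T]/(h)$.*

(c) *Uniformly in $t$, $\ \ell\,\mu_\ell(\operatorname{tr}\gamma\equiv t\bmod\ell)=1+O(\ell^{-2})$.*

*Proof.* Consider $(c,\text{multiplier}):\mathrm{GSp}_{2g}\to\mathbb A^g\times\mathbb G_m$. Over $\mathbb Q$, after extracting a square root of the multiplier, this is the Steinberg map of $G$ times $\mathbb G_m$. It is flat with reduced fibres. Each geometric fibre is a homogeneous bundle whose fibre is the unipotent variety of a reductive group [St, Sl]. That variety has rational singularities [He], so (Q1) applies.

We obtain a continuous joint density. Its restriction to each multiplier is the density for that multiplier, because $\mu_\ell$ varies weakly continuously with the multiplier. This proves (a).

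By Lang's theorem, the semisimple elements over $\mathbb F_\ell$ with $c(\gamma)=h$ form one $G(\mathbb F_\ell)$-orbit. Their centralizer $Z\subset G$ is connected reductive of rank $g$. By Steinberg's theorem it has $\ell^{\dim Z-g}$ rational unipotent elements. Jordan decomposition therefore gives
$$1+\xi_\ell(h)=\ell^{\dim Z}/\#Z(\mathbb F_\ell)=1+O(1/\ell).$$
For $\ell\nmid m_0$, (Q1) gives $\nu_\ell=1+\xi_\ell+O(1/\ell)$. If also $\ell\nmid\Delta(h)$, then $Z=T_h$ and $c$ is smooth along the fibre, so the error vanishes. This proves (b).

For (c), work modulo $\ell$ and let $e_1,e_2$ span an isotropic plane. The maps $1+\sum s_{ij}e_i\langle e_j,\cdot\rangle$, with $(s_{ij})$ a symmetric $2\times2$ matrix, form a subgroup $U$ of $G(\mathbb F_\ell)$. Put $w_i=\gamma e_i$. The trace is exactly equidistributed on $\gamma U$ unless
$$\langle e_1,w_1\rangle=0,\qquad \langle e_2,w_2\rangle=0,\qquad\langle e_1,w_2\rangle=-\langle e_2,w_1\rangle.$$
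It suffices to show that this event has probability $O(\ell^{-3})$.

The pair $(w_1,w_2)$ is uniform among independent orthogonal pairs. The first condition has probability $O(1/\ell)$. If $w_1\notin\mathrm{span}(e_1,e_2)$, the other two are independent affine conditions on $w_2\in w_1^\perp$. The case $w_1\in\mathrm{span}(e_1,e_2)$ has probability $O(\ell^{-2})$ and leaves at least one nontrivial condition on $w_2$. ∎

## 4. A uniform bound for orbital integrals

Fix $h\in\mathbb Z^g$. Let $O_h$ be the variety of semisimple similitudes of multiplier $p$ with $c(\gamma)=h$. It is a single geometric $G$-orbit, cut out by equations of degree at most $2g$. Write $n=\dim O_h$. In this section $\ell=p$ is allowed.

We normalize measures by the form $B(Y,Y')=\frac12\operatorname{tr}(YY')$. On a nondegenerate space, the lattice or parallelepiped spanned by a basis has volume $|\det\mathrm{Gram}|^{1/2}$. This gives Haar measures on $G$ and on the centralizers $I_\gamma\subset G$. It also gives the quotient measure $|\omega|$ on $O_h(\mathbb Q_\ell)$, whose tangent space at $\gamma$ is $\mathfrak g/\mathfrak i_\gamma\cong\mathfrak i_\gamma^\perp$. Put
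$$\sigma_\ell(h)=\frac1{\operatorname{vol}G(\mathbb Z_\ell)}\int_{O_h(\mathbb Q_\ell)\cap M_{2g}(\mathbb Z_\ell)}\varphi_\ell\,|\omega| .$$

Let $E$ be the splitting field of $f_h$ over $\mathbb Q_\ell$, with ring of integers $\mathcal O$. Write $|\cdot|$ for the extension of $|\cdot|_\ell$ to $E$. Order the roots so that $z_iz_{2g+1-i}=p$, and put $z=\mathrm{diag}(z_1,\dots,z_{2g})$. With $\alpha$ running over the roots of $G$, define
$$D=\prod_{\alpha(z)\ne1}(1-\alpha(z))\in\mathbb Q^\times .$$
This number does not depend on $\ell$.

Suppose $\Delta(h)\ne0$. Then $D=\pm\Delta(h)/p^d$. In logarithmic coordinates on a maximal torus, the Jacobian of $c$ has square $\pm\Delta(h)$. The Weyl integration formula thus gives
$$\nu_\ell(h)=|\Delta(h)|_\ell^{1/2}\sigma_\ell(h)\qquad(\ell\ne p,\ \Delta(h)\ne0).\tag{3}$$

The next lemma is an $\ell$-adic form of the principle that degree bounds volume; compare [Oe]. "Bounded" means bounded in terms of $g$ alone.

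**Lemma 2.** *Let $y_1,\dots,y_n$ be rational functions of bounded degree on $O_h$, defined over $E$. The integral of $|dy_1\wedge\dots\wedge dy_n|$ over $\{\gamma\in O_h(\mathbb Q_\ell):\text{all }y_i(\gamma)\in\mathcal O\}$ is bounded.*

*Proof.* Proper Zariski closed subsets have measure zero and may be discarded. Write $y_i=\sum_je_jy_{ij}$, where $(e_j)$ is a $\mathbb Z_\ell$-basis of $\mathcal O$. Since $[E:\mathbb Q_\ell]$ is bounded, the $y_{ij}$ are rational functions over $\mathbb Q_\ell$ of bounded degree. They take values in $\mathbb Z_\ell$ on the domain of integration.

The integrand is at most the sum of the boundedly many densities $|dy_{1j_1}\wedge\dots\wedge dy_{nj_n}|$. By change of variables, the integral of each is at most the integral over $\mathbb Z_\ell^n$ of the number of preimages with nonzero Jacobian. Such preimages are isolated solutions of a polynomial system of bounded degree in $4g^2$ variables. Bézout's theorem bounds their number. ∎

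**Proposition 3.** *For every $h$ and every prime $\ell$,*
$$\sigma_\ell(h)\ll|D|^{-1/2}\,|p|^{-d/2}\prod_{i=1}^g|z_i|^{-(g-i)},$$
*with a constant independent of $h,\ell,p$. In particular $\sigma_\ell(h)\ll|D|_\ell^{-1/2}$ for $\ell\ne p$.*

*Proof.* **Step 1: choosing a flag.** The group $I_z$ is a product of general linear and symplectic groups. It is defined over $\mathbb Q$ and depends only on which $z_i$ coincide. Its torsors over fields are trivial, so $G\to G/I_z$ has a rational section. Fix one for each of the finitely many possibilities.

The variety $G/I_z$ is the orbit of the tuple of eigenprojectors of $z$. The eigenprojectors of $\gamma\in O_h$ are polynomials in $\gamma$ of degree less than $2g$. We obtain a rational map $s:O_h\to G$ over $E$, of bounded degree, with $\gamma=s(\gamma)zs(\gamma)^{-1}$. Put $\mathfrak b_\gamma=\mathrm{Ad}(s(\gamma))\mathfrak b$.

The flag variety is covered over $\mathbb Z$ by the Weyl translates of the big cell. Each of its $E$-points has integral coordinates in one of these affine spaces, so we may treat one chart at a time. Let $\mathcal Y$ be the list consisting of the matrix entries of $\gamma$ and the coordinates of $\mathfrak b_\gamma$.

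At a point $\gamma$ where all $y\in\mathcal Y$ are integral, define the lattice
$$\mathcal L=\{Y\in\mathfrak i_\gamma^\perp\otimes E:\ dy(Y)\in\mathcal O\text{ for all }y\in\mathcal Y\}.$$
The $dy$ generate the dual lattice, so some $n$ of them form a basis of it. For those, $|\omega|=|\omega(\mathcal L)|\,|dy_1\wedge\dots\wedge dy_n|$ at $\gamma$, where $|\omega(\mathcal L)|=|\det\mathrm{Gram}(\mathcal L)|^{1/2}$. There are boundedly many choices of $y_1,\dots,y_n$, and $\operatorname{vol}G(\mathbb Z_\ell)\gg1$. By Lemma 2, it suffices to prove the asserted bound for $|\omega(\mathcal L)|$.

**Step 2: two constraints on $\mathcal L$.** The derivative of $\gamma$ in the direction $Y$ is $[Y,\gamma]$. Differentiating $\gamma=szs^{-1}$ shows that $ds(Y)s^{-1}\in Y+\mathfrak i_\gamma$. Hence every $Y\in\mathcal L$ satisfies
$$[Y,\gamma]\in M_{2g}(\mathcal O),\qquad Y\in\mathfrak g(\mathcal O)+\mathfrak b_\gamma+\mathfrak i_\gamma.\tag{4}$$
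After conjugating by $G(\mathcal O)$ we may assume $\mathfrak b_\gamma=\mathfrak b$. Then $\gamma$ is integral and upper triangular, with diagonal $z$.

Let $\mathfrak m\subset\mathfrak u$ be the image under $\mathrm{Ad}(s(\gamma))$ of the sum of the positive root spaces with $\alpha(z)\ne1$. It is a totally isotropic subspace of $\mathfrak i_\gamma^\perp$ of dimension $n/2$. It is orthogonal to $\mathfrak b+\mathfrak i_\gamma$. Put $\mathfrak m_0=\mathfrak m\cap\mathfrak g(\mathcal O)$. By (4), $B(\mathcal L,\mathfrak m_0)\subset\frac12\mathcal O$.

For lattices $L_1=aL_0$, write $[L_1:L_0]=|\det a|$. Extend a basis of $\mathcal L\cap\mathfrak m$ to a basis of $\mathcal L$. The Gram matrix has the shape $\left(\begin{smallmatrix}0&P\\P^{T}&*\end{smallmatrix}\right)$. Therefore
$$|\omega(\mathcal L)|=|\det P|\ll[\mathcal L\cap\mathfrak m:\mathfrak m_0].$$

**Step 3: bounding the index.** We have $[Y,\gamma]=\gamma\cdot(\mathrm{Ad}\,\gamma^{-1}-1)Y$. The operator $\mathrm{Ad}\,\gamma^{-1}-1$ preserves $\mathfrak m$, and its determinant there is
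$$J=\prod_{\alpha>0,\ \alpha(z)\ne1}(\alpha(z)^{-1}-1).$$
Put $\mathfrak u_1=\{Y\in\mathfrak u(E):\gamma Y\text{ is integral}\}$, which contains $\mathfrak u(\mathcal O)$. By (4),
$$[\mathcal L\cap\mathfrak m:\mathfrak m_0]\le|J|^{-1}[\mathfrak u_1\cap\mathfrak m:\mathfrak m_0]\le|J|^{-1}[\mathfrak u_1:\mathfrak u(\mathcal O)].$$

The entries $Y_{ij}$ with $i<j\le2g+1-i$ are integral coordinates on $\mathfrak u$. Moreover $(\gamma Y)_{ij}$ equals $z_iY_{ij}$ plus a combination of coordinates with smaller $j-i$. This system is triangular, so
$$[\mathfrak u_1:\mathfrak u(\mathcal O)]\le\prod_{i\le g}|z_i|^{-(2g+1-2i)}.$$
Finally, $D=\pm J^2\prod_{\alpha>0}\alpha(z)$ and $\prod_{\alpha>0}\alpha(z)=\prod_{i\le g}(z_i^2/p)^{g+1-i}$. Hence
$$|J|^{-1}=|D|^{-1/2}|p|^{-d/2}\prod_{i\le g}|z_i|^{g+1-i}.$$
Multiplying the last two displays gives the result. ∎

## 5. The mass of an isogeny class

We recall the standard lattice count; compare [K] and [AAGG, §2.1].

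Let $A_0/\mathbb F_p$ have Frobenius polynomial $f_h$. By Tate's theorem it is unique up to isogeny. Let $V_\ell$ be its rational Tate module, or its rational Dieudonné module if $\ell=p$. Since the base field is $\mathbb F_p$, Frobenius acts $\mathbb Q_\ell$-linearly for every $\ell$.

A rational polarization $\lambda$ makes $V_\ell$ symplectic. Frobenius $\gamma$ then defines a $G(\mathbb Q_\ell)$-orbit in $O_h(\mathbb Q_\ell)$. Let $I_\lambda/\mathbb Q$ be the unitary group of $\mathrm{End}^0(A_0)$ for the Rosati involution. By Tate's theorem, it is the centralizer of $\gamma$ over each $\mathbb Q_\ell$.

Consider the ppavs with a quasi-isogeny to $A_0$ that carries their polarization exactly to $\lambda$. They correspond to the $I_\lambda(\mathbb Q)$-orbits of families of self-dual $\gamma$-stable lattices $\Lambda_\ell\subset V_\ell$, almost all equal to $T_\ell A_0$. Such lattices are automatically stable under the adjoint $p\gamma^{-1}$. Automorphism groups correspond to stabilizers. Splitting into adelic orbits gives
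$$M(h)=\sum_\lambda\frac{\tau(I_\lambda)}{\operatorname{vol}I_\lambda(\mathbb R)}\prod_\ell\sigma_\ell(\lambda),\qquad \sigma_\ell(\lambda)=\sum_{\Lambda_\ell\bmod I_\lambda(\mathbb Q_\ell)}\frac{\varphi_\ell(\gamma\mid\Lambda_\ell/\ell)}{\operatorname{vol}\mathrm{Stab}(\Lambda_\ell)}.\tag{5}$$
Here $\lambda$ runs over rational polarizations modulo $\mathrm{End}^0(A_0)^\times$, and $\tau$ is the Tamagawa number. The number $\sigma_\ell(\lambda)$ is the contribution of the corresponding $G(\mathbb Q_\ell)$-orbit to $\sigma_\ell(h)$.

By [Wa, Theorem 6.1], $I_\lambda$ is a product of Weil restrictions of groups of two kinds:

- unitary groups of hermitian spaces over CM fields, whose quadratic characters we call $\chi_j$;
- for the Weil number $\sqrt p$, an inner form of a symplectic group.

These groups satisfy the Hasse principle and have Tamagawa numbers $2$ and $1$ respectively [We, PR]. The form $B$ is rational on $\mathrm{Lie}\,I_\lambda$, so our measures multiply to the Tamagawa measure. Products over $\ell$ are taken in increasing order. No convergence factors are needed, since the Euler product of each $L(1,\chi_j)$ converges to that value.

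Let $s_1\le\dots\le s_g\le\frac12$ be the $g$ smallest $p$-adic valuations of the roots of $f_h$, and put $S_k=s_1+\dots+s_k$. We call $h$ *ordinary* if $s_g=0$.

**Proposition 4.** *We have $M(h)\ll p^{d/2+\varepsilon}$ for every ordinary $h\in\mathcal B$. In every slice,*
$$\sum_{h\text{ not ordinary}}M(h)\ll p^{d-1/2-1/(2g)+\varepsilon}.$$

*Proof.* We may assume $M(h)\ne0$. The group $I_\lambda(\mathbb R)$ is a product of compact unitary and symplectic groups with their standard trace forms. Its volume therefore takes finitely many values. All polarizations are equivalent over $\mathbb R$, so by the Hasse principle $\lambda$ is determined by its local orbits. Thus (5) gives $M(h)\ll\prod_\ell\sigma_\ell(h)$.

Let $\Sigma$ be the set of primes dividing $2p\operatorname{disc}(\operatorname{rad}f_h)$ or $m_0$. Then $\#\Sigma\ll\log p/\log\log p$. For $\ell\notin\Sigma$, the ring $\mathbb Z_\ell[\gamma]$ is étale. Unimodular hermitian and symplectic lattices of given rank over unramified rings are unique. So in this case
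$$\sigma_\ell(h)=\frac{\ell^{\dim I_\gamma}}{\#I_\gamma(\mathbb F_\ell)}=(1+O(\ell^{-2}))\prod_jL_\ell(1,\chi_j).$$

We have $L(1,\chi_j)\ll p^\varepsilon$, since the conductors are $p^{O(1)}$. Also $C^{\#\Sigma}\ll p^\varepsilon$ for any constant $C$. The number $D$ is a unit outside $\Sigma$, so $\prod_{\ell\in\Sigma}|D|_\ell^{-1}=|D|_\infty\le2^{2g^2}$. Proposition 3 now gives
$$M(h)\ll p^{d/2+\sum_i(g-i)s_i+\varepsilon}=p^{d/2+S_1+\dots+S_{g-1}+\varepsilon}.$$
This proves the first claim.

The roots $z_i+p/z_i$ of $h$ have valuation at least $s_i$, so $\operatorname{ord}_p c_k\ge S_k$. Since $S_k\le k/2$, there are $O(p^{k/2-S_k})$ choices for each $c_k$ with $k\geq2$. In a slice, the $h$ with given $(s_i)$ therefore contribute $O(p^{d-1/2+S_1-S_g+\varepsilon})$. If $h$ is not ordinary, then $S_g-S_1\ge s_g\ge1/(2g)$. There are $O(1)$ possibilities for $(s_i)$. ∎

## 6. A short Euler product for most polynomials in every slice

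For $y<p$ put $R_y(h)=\prod_{\ell\le y}\nu_\ell(h)$. By Lemma 1, there is a constant $C$ with
$$R_y(h)\ll(\log y)^C\quad\text{for all }h.\tag{6}$$

**Proposition 5.** *There is a constant $a_0$ with the following property. Put $y_0=(\log p)^{a_0}$. In every slice, all but $O(p^{(d-1)/2-1/4})$ polynomials satisfy*
$$p^{-d/2}M(h)=(1+o(1))\,\nu_\infty(h^*)R_{y_0}(h),$$
*uniformly as $p\to\infty$.*

*Proof.* **Step 1: good polynomials.** The splitting fields of the $f_h$ with $h\in\mathcal B$, and their subfields, have degree at most $2^gg!$ and discriminant $p^{O(1)}$. Apply (Q2) in this range, with $\eta$ so small that there are $O(p^{1/10})$ exceptional fields. Choose $a_0\ge2$ so that its estimate applies for $y\ge y_0$.

Let $\mathcal K$ be the set of squarefree divisors, of either sign, of the numbers $2m_0p\operatorname{disc}L$, where $L$ is exceptional or $L=\mathbb Q$. Then $\#\mathcal K\ll p^{1/8}$. Put
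$$r'(h)=\begin{cases}4p+c_2&\text{if $g=2$ and $c_1=0$,}\\ r(h)&\text{otherwise.}\end{cases}$$
Call $h$ *good* if it is irreducible, $p\nmid\Delta(h)$, and $r'(h)$ is not of the form $kj^2$ with $k\in\mathcal K$ and $j\in\mathbb Z$.

**Step 2: most polynomials in a slice are good.** The roots of any $h\in\mathcal B$ are $O(\sqrt p)$. Counting coefficients of the factors shows that products of polynomials of degrees $e$ and $g-e$ make up a proportion $O(p^{-e(g-e)/2})$ of the slice. By (1), the condition $p\mid\Delta(h)$ has proportion $O(1/p)$.

Write $r(h)=U^2-4pV^2$, where
$$U=c_g+4pc_{g-2}+\cdots,\qquad V=c_{g-1}+4pc_{g-3}+\cdots,\qquad c_0=1.$$
Fix $k$ and $c_1,\dots,c_{g-1}$ with $V\ne0$. The equation $U^2-kj^2=4pV^2$ has $O(p^\varepsilon)$ solutions of size $p^{O(1)}$. This follows by counting ideal divisors and units in $\mathbb Q(\sqrt k)$, or ordinary divisors if $k=1$.

If $g\ge3$, the condition $V=0$ has proportion $O(1/p)$ in the slice. If $g=2$, it means $c_1=0$, and then $4p+c_2=kj^2$ has $O(\sqrt p)$ solutions for each $k$. Altogether, the proportion of $h$ that are not good is $O(p^{-1/4})$.

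**Step 3: a local unit that is not a norm.** Let $h$ be good. We may assume its roots lie in $(-2\sqrt p,2\sqrt p)$, since otherwise both sides of the claimed formula vanish. Let $\beta$ be a root, and put $K^+=\mathbb Q(\beta)$ and $K=K^+(\sqrt{\beta^2-4p})$. Then $K$ is a CM field. By Honda–Tate theory $A_0$ exists, with $\mathrm{End}^0(A_0)=K$.

Let $\chi$ be the quadratic character of $K/K^+$, and let $\chi_\ell$ be its component on $(K^+\otimes\mathbb Q_\ell)^\times$. We claim:

$(*)$ *If $L$ is exceptional or $L=\mathbb Q$, there are a prime $\ell\nmid2m_0p\operatorname{disc}L$ and a unit $u\in\mathbb Z_\ell[\beta]^\times$ with $\chi_\ell(u)=-1$.*

Since $h$ is good, there is a prime $\ell\nmid2m_0p\operatorname{disc}L$ with $\operatorname{ord}_\ell r'(h)$ odd. In the general case, take a nonsquare $u\in\mathbb Z_\ell^\times$. In terms of Hilbert symbols,
$$\chi_\ell(u)=\prod_{w\mid\ell}(u,\beta^2-4p)_w=(u,r(h))_\ell=-1.$$
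In the case $g=2$, $c_1=0$, we have $\ell\nmid2c_2$, so $\mathbb Z_\ell[\beta]$ is étale. Also $\beta^2-4p=-r'(h)$ has odd valuation at each $w\mid\ell$. Take $u$ to be a nonsquare at exactly one such $w$. This proves $(*)$.

**Step 4: an exact formula.** The classes $\lambda$ in (5) are $\lambda_0b$, where $\lambda_0$ is a fixed polarization and $b\in K^+$ is totally positive, taken modulo norms from $K$. The group $I_\lambda$ is the norm-one torus, with $\tau=2$ and real volume $(2\pi)^g$.

Likewise, the orbits in $O_h(\mathbb Q_\ell)$ are indexed by $b_\ell\in(K^+\otimes\mathbb Q_\ell)^\times$ modulo norms. By class field theory, a family $(b_\ell)$ with almost all terms trivial comes from a totally positive $b$ exactly when $\prod\chi_\ell(b_\ell)=1$. The class of $b$ is then unique. Hence
$$(2\pi)^gM(h)=\prod_\ell\sigma_\ell(h)+\prod_\ell\sum_{b_\ell}\chi_\ell(b_\ell)\sigma_\ell(\lambda_0b_\ell).$$

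Take $\ell$ and $u$ from $(*)$ with $L=\mathbb Q$. Every self-dual $\gamma$-stable lattice is a $\mathbb Z_\ell[\beta]$-module. Multiplying the form by $u$ therefore changes neither the set of these lattices nor their stabilizers. Since $\varphi_\ell=1$, we get $\sigma_\ell(\lambda_0b_\ell u)=\sigma_\ell(\lambda_0b_\ell)$. So the second product vanishes.

Since $p\nmid\Delta(h)$, the ring $\mathbb Z_p[\gamma,p\gamma^{-1}]$ is étale, and $\sigma_p(h)=L_p(1,\chi)=1+O(1/p)$. Formulas (2) and (3) and the product formula give
$$p^{-d/2}M(h)=(1+O(1/p))\,\nu_\infty(h^*)\prod_{\ell\ne p}\nu_\ell(h).$$

**Step 5: truncation.** Let $\rho=\mathrm{Ind}_{K^+}^{\mathbb Q}\chi$. By Lemma 1(b), $\nu_\ell(h)=L_\ell(1,\rho)$ for $\ell\nmid 2m_0p\Delta(h)$, and $\nu_\ell(h)=1+O(1/\ell)$ in general. So
$$\log\prod_{\ell>y_0,\ \ell\ne p}\nu_\ell(h)=\sum_\psi\sum_{\ell>y_0}\frac{\psi(\mathrm{Frob}_\ell)}\ell+O\Big(\frac{\log p}{y_0}\Big),$$
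where $\psi$ runs over the irreducible constituents of $\rho$, with multiplicity.

Each $\psi$ is a faithful character of some $\mathrm{Gal}(L/\mathbb Q)$. By Frobenius reciprocity, its restriction to the absolute Galois group of $K^+$ contains $\chi$. Hence $K\subset K^+L$. Thus $K/K^+$ is unramified above every prime not dividing $\operatorname{disc}L$. By $(*)$, $L$ is neither exceptional nor $\mathbb Q$. Now (Q2) and partial summation show that each inner sum is $o(1)$, uniformly in $h$. ∎

## 7. Averaging

We use three weights $W$ on $\mathcal B$. Each comes with a measure $\theta_\infty$ on $[-4^g,4^g]^g$ and probability measures $\theta_\ell$ on $\mathbb Z_\ell^g$.

| $W(h)$ | $\theta_\infty$ | $\theta_\ell$ |
|---|---|---|
| $1$ | Lebesgue | Haar |
| $\sqrt p\,1_{c_1=-t}$ | Lebesgue on $h_1^*=-t/\sqrt p$ | Haar on $c_1=-t$ |
| $\Lambda(h(p+1))$ | Lebesgue | Haar conditioned on $\ell\nmid h(p+1)$ |

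Write $\mathbb E[F]=p^{-d/2}\sum_{h\in\mathcal B}W(h)F(h)$. All estimates below are uniform in $t$.

**Lemma 6.** *Fix $a>0$. For every box $Q\subset[-4^g,4^g]^g$, every $m\le(\log p)^a$ and every $h_0\in\mathbb Z^g$,*
$$\mathbb E\big[1_{h^*\in Q}\,1_{h\equiv h_0\ (m)}\big]=\theta_\infty(Q)\prod_{\ell\mid m}\theta_\ell(h_0+m\mathbb Z_\ell^g)+O_a((\log p)^{-a}).$$

*Proof.* For the first two weights this is a count of lattice points in a box.

For the third, put $q=p+1$. The values $h(q)$ lie in an interval $(X,X+H]$ with $X\asymp p^g$ and $H\asymp p^{g-1/2}$. Since $g\ge2$, we have $X^{3/4}\ll H\ll X^{1-1/(2g)}$, so (Q3) applies.

First replace $\Lambda$ by $\Lambda^\sharp$. For fixed $c_1,\dots,c_{g-1}$, the value $h(q)$ runs through a residue class modulo $m$ in an interval of length $O(p^{g/2})$. The fundamental lemma of the sieve, with level $p^{1/2}$, evaluates this sum with error $O(p^{g/2}(\log p)^{-a})$. Summing over $c_1,\dots,c_{g-1}$ gives the stated main term.

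It remains to treat $\Lambda-\Lambda^\sharp$. Put $F_i(\alpha)=\min(p^{i/2},\|\alpha\|^{-1})$. Apply Fourier inversion and (Q3), and sum the geometric series in each $c_i$. This gives
$$\sum_{h^*\in Q,\ h\equiv h_0\ (m)}(\Lambda-\Lambda^\sharp)(h(q))\ll\frac H{(\log p)^{a+g}}\int_0^1\prod_{i=1}^gF_i(mq^{g-i}\alpha)\,d\alpha.$$
The integral does not depend on $m$, so take $m=1$. For $i\ge2$,
$$\frac1q\sum_{j\bmod q}F_i\Big(\frac{\alpha+j}q\Big)\ll p^{i/2-1}\log p.$$
Hence every $1$-periodic function $\Phi\ge0$ satisfies
$$\int_0^1F_i(\alpha)\Phi(q\alpha)\,d\alpha\ll p^{i/2-1}\log p\int_0^1\Phi .$$
Apply this for $i=g,\dots,2$, and then use $\int_0^1F_1\ll\log p$. The integral is $O(p^{d/2}H^{-1}(\log p)^g)$, as required. ∎

**Proposition 7.** *For each of the three weights and each large fixed $w$,*
$$\limsup_{p\to\infty}\ \mathbb E\,\big|p^{-d/2}M-\nu_\infty R_w\big|\ll w^{-1/3}.\tag{7}$$
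*Moreover,*
$$p^{-d}\sum_hW(h)M(h)=\int\nu_\infty\,d\theta_\infty\ \prod_{\ell\ne p}\int\nu_\ell\,d\theta_\ell+o(1).\tag{8}$$

*Proof.* In each case $\int\xi_\ell\,d\theta_\ell\ll\ell^{-2}$. For the first weight the integral is zero, and for the second this is Lemma 1(c). For the third, note that $\xi_\ell\ll1/\ell$ has Haar mean zero and we remove a set of measure $1/\ell$. Also $\theta_\ell(\ell\mid\Delta)\ll1/\ell$ by (1). Lemma 1(b) then gives
$$\int\nu_\ell\,d\theta_\ell=1+O(\ell^{-2}).\tag{9}$$

Let $w\le y<y'\le\min(y^2,y_0)$. Since $\sum_{y<\ell\le y'}1/\ell\ll1$, taking logarithms in Lemma 1(b) gives
$$\Big|\prod_{y<\ell\le y'}\nu_\ell-1\Big|\ll\Big|\sum_{y<\ell\le y'}\xi_\ell\Big|+\sum_{y<\ell\le y'}\frac{1_{\ell\mid\Delta}}\ell+\frac1y .$$
Apply Lemma 6 to the moduli $\ell$ and $\ell\ell'$, with $a$ large in terms of $a_0$ and $g$. The middle term has average $O(1/y)$. For the first term,
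$$\mathbb E\Big|\sum_{y<\ell\le y'}\xi_\ell\Big|^2\ll\sum_{\ell>y}\ell^{-2}+\Big(\sum_{\ell>y}\ell^{-2}\Big)^2+\frac1{y_0}\ll\frac1y .$$
By Cauchy–Schwarz and (6), $\mathbb E|R_{y'}-R_y|\ll(\log y)^Cy^{-1/2}$. Summing over $y=w,w^2,w^4,\dots$ gives
$$\mathbb E|R_{y_0}-R_w|\ll w^{-1/3}.$$
In particular, $\mathbb E[R_{y_0}]$ stays bounded as $p\to\infty$.

By Proposition 4, the polynomials excluded in Proposition 5 contribute $O(p^{-1/(2g)+\varepsilon})$ to $\mathbb E[p^{-d/2}M]$. By (6), they contribute $O(p^{-1/4+\varepsilon})$ to $\mathbb E[\nu_\infty R_{y_0}]$. For the first and third weights, these bounds follow by summing over the $O(\sqrt p)$ slices and using $W\ll\log p$. Proposition 5 now gives (7).

Fix $w$. By Lemma 1(a) and compactness, $\nu_\infty R_w$ can be approximated uniformly by combinations of the indicator functions in Lemma 6. The modulus and the partition into boxes can be chosen independently of $p$. Hence
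$$\mathbb E[\nu_\infty R_w]=\int\nu_\infty\,d\theta_\infty\prod_{\ell\le w}\int\nu_\ell\,d\theta_\ell+o(1).$$
Letting $w\to\infty$ and using (7) and (9) gives (8). ∎

## 8. Proofs of the main results

### Theorem A

Apply (8) with $\varphi=1$ and the second weight. By continuity of the densities, the integrals are $\mathrm{ST}_g(t/\sqrt p)$ and $v_\ell(p,t)$. This gives the asymptotic formula for ppavs.

On similitudes of multiplier $p$, the trace map has a section over $\mathbb Z_\ell$. Take $\left(\begin{smallmatrix}0&-p\\1&t\end{smallmatrix}\right)$ on one hyperbolic plane and $\left(\begin{smallmatrix}0&-p\\1&0\end{smallmatrix}\right)$ on the others. The trace is smooth along this section, so $v_\ell(p,t)\ge\ell/\#G(\mathbb F_\ell)$. Together with (9), this bounds the product above and below.

In genus $2$, the Torelli map is injective and preserves automorphism groups. By Weil's classification, it misses only polarized products of elliptic curves and Weil restrictions from $\mathbb F_{p^2}$. These have mass $O(p^2)=o(p^{5/2})$.

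In genus $3$ we argue as in [MY, §1]. Geometrically decomposable ppavs have mass $O(p^4)$. Every other ppav is a Jacobian or the quadratic twist of one. In the non-hyperelliptic case exactly one of these holds, and the automorphism group has twice the order of that of the curve. In the hyperelliptic case both hold and the groups agree. So the indecomposable mass at $t$ is the average of the masses of curves at $t$ and $-t$. ∎

### Theorem C

Apply (8) with the third weight. The archimedean integral is $1$, and
$$\int\nu_\ell\,d\theta_\ell=(1-1/\ell)^{-1}\int_{\ell\nmid\det(1-\gamma)}\varphi_\ell\,d\mu_\ell .\tag{10}$$
For fixed $c_1,\dots,c_{g-1}$, only $O(\log p)$ values of $c_g$ make $h(p+1)$ a perfect power. By Proposition 4 these are negligible. At prime values, $\Lambda(h(p+1))\sim g\log p$. Taking $\varphi=1$ proves the first formula.

For cyclicity, let $\varphi_\ell$ be the indicator of $\dim\ker(1-\gamma)\le1$ for each $\ell\le w$. Then (8) with $W=1$ gives the probability that $A(\mathbb F_p)$ is cyclic at all $\ell\le w$. It is the partial product over $\ell\leq w$, up to $o(1)$.

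If $A(\mathbb F_p)$ is not cyclic at some $\ell>w$, then $\ell^2\mid h(p+1)$. Varying $c_g$ shows that the proportion of such $h\in\mathcal B$ is
$$\ll\sum_{w<\ell\ll p^{g/2}}(\ell^{-2}+p^{-g/2})\ll1/w+o(1).$$
By (6) and (7) with $\varphi=1$, these $h$ carry probability $O(w^{-1/3})+o(1)$. The factors of the infinite product are $1+O(\ell^{-2})$, because $\nu_\ell\ll1$ gives $\mu_\ell(\ell^2\mid\det(1-\gamma))\ll\ell^{-2}$. Now let $w\to\infty$. ∎

### Corollary D

A genus $2$ curve $C/\mathbb F_p$ arises from exactly $\#\mathrm{GL}_2(\mathbb F_p)/\#\mathrm{Aut}(C)$ squarefree binary sextic forms. A proportion $O(1/p)$ of all these forms have vanishing leading coefficient. So, for any property $\mathcal P$,
$$\operatorname{Prob}_{\text{squarefree sextics}}(\text{the Jacobian has }\mathcal P)=\Pr\nolimits_p(\mathcal P)+O(1/p).\tag{11}$$
The local factors in Theorem C are the matrix proportions evaluated in [CFHS]. The omitted factor at $p$ tends to $1$. By Huxley's theorem [Hu], the density of primes in $[(\sqrt p-1)^4,(\sqrt p+1)^4]$ is asymptotic to $1/(2\log p)$. Conjectures 2 and 5 follow.

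A curve $C$ with a marked rational Weierstrass point $P$ arises from $p(p-1)/\#\mathrm{Aut}(C,P)$ monic squarefree quintics. So (11) holds for quintics when each Jacobian is weighted by its number of rational Weierstrass points. Under $\mathrm{Sp}_4(\mathbb F_2)\cong S_6$, this weight is the class function $\varphi_2$ that counts fixed points.

The elements of $S_6$ without eigenvalue $1$ on $\mathbb F_2^4$ are the $120$ six-cycles, the $40$ elements of type $(3,3)$, and the $144$ five-cycles. Only the five-cycles have a fixed point, and each has exactly one. By (10), the factor at $2$ is multiplied by $144/304=9/19$. This is Conjecture 3. ∎

### Theorem B

Since $H/x\to\infty$, each class modulo a prime $p\le x$ contains $(1+o(1))(2H/p)^7$ coefficient vectors, uniformly. Primes dividing the leading coefficient or the discriminant contribute $O(\log\log x)$ on average. By (11) and Theorem A, the average of $\pi_F(x;t)$ is therefore
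$$(1+o(1))\,\mathrm{ST}_2(0)\sum_{p\le x}p^{-1/2}\prod_{\ell\ne p}v_\ell(p,t).$$

Each $v_\ell(p,t)$ is continuous in $p\in\mathbb Z_\ell^\times$ and equals $1+O(\ell^{-2})$. By the prime number theorem in arithmetic progressions, the sum is asymptotic to
$$\frac{2\sqrt x}{\log x}\prod_\ell\int_{\mathbb Z_\ell^\times}v_\ell(u,t)\,du,$$
where $du$ is Haar probability measure. These integrals are the local factors of $C_t$. Finally, Weyl's formula gives
$$\mathrm{ST}_2(0)=\frac1{8\pi^2}\int_{-2}^2 4b^2(4-b^2)\,db=\frac{64}{15\pi^2}.\qquad∎$$
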